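\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{construct}[defn]{Construction}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\PS}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}_4}
\newcommand{\Fbb}{\overline{\mathcal{F}_4}}
\newcommand{\Fhat}{\widehat{\mathcal{F}_4}}
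\newcommand{\Fsig}{\overline{\mathcal{F}_4}^{\,\Sigma}}
\newcommand{\Fcox}{\overline{\mathcal{F}_4}^{\,\mathrm{cox}}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title{Universal Degenerations of K3 Surfaces of Degree 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an explicit toroidal compactification of the moduli space of K3 surfaces of degree 4 over which the universal surface extends, after a finite cover, to a flat projective family of semi-log canonical surfaces with trivial dualizing sheaf. Its fan comes from the secondary fan of the 37 simple roots of the Vinberg--Kaplinskaya reflection group. We also prove that there is no such family over the compactification given by the Coxeter fan. Thus, unlike in degree 2, no stable pair compactification in degree 4 is given by the Coxeter fan or by a coarsening of it.
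\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}

Let $\FF$ be the moduli space of polarized K3 surfaces $(X,L)$ of degree 4 with at worst ADE singularities. The boundary of its Baily--Borel compactification $\Fbb$ consists of nine curves, which correspond to Type II degenerations, and one point, the \emph{cusp}, which corresponds to Type III degenerations. Jones \cite{Jon25} constructed families over the nine curves and classified their stable models. He found that a boundary curve can carry several stable models.

One would like to choose among these models, and among the far more numerous models of Type III, so that the choices fit into a single family over a compactification of $\FF$. Toroidal compactifications are the natural candidates. They depend on a fan at the cusp, and the problem is to find a fan that works.

In degree 2 the answer comes from a reflection group. Alexeev, Engel and Thompson \cite{AET23} showed that the Coxeter fan carries a family of stable pairs. In degree 4 the lattice at the cusp again has a reflection group of finite index, so there is again a Coxeter fan. We show that this fan does not work, and we give an explicit refinement that does.

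\subsection{Description of the Results}

We abbreviate semi-log canonical to slc.

\begin{defn}\label{def:extends}
Let $F$ be a normal compactification of $\FF$. We say that \emph{the universal K3 surface extends over $F$} if there are a finite surjective morphism $S\to F$ with $S$ normal, a flat projective morphism $\pi\colon\cX\to S$, a relatively ample line bundle $\cN$ and an integer $n>0$ such that:
\begin{enumerate}
\item every fiber of $\pi$ is an slc surface with trivial dualizing sheaf;
\item if $s\in S$ lies over $(X,L)\in\FF$, then $(\cX_s,\cN_s)\simeq(X,L^n)$.
\end{enumerate}
\end{defn}

The finite cover accounts for automorphisms. A family over a separated Deligne--Mumford stack with coarse space $F$ gives a family in this sense.

The lattice at the cusp is $N=H\oplus E_8^{\oplus2}\oplus\langle-4\rangle$, of signature $(1,18)$. Its reflection group $W$ has a set $\Pi$ of 37 simple roots \cite{VK78}. The $W$-translates of the faces of the chamber
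$$C=\{\lambda\in N_\R:\lambda\cdot\alpha\geq0\text{ for all }\alpha\in\Pi\}$$
form the \emph{Coxeter fan}. We denote its toroidal compactification by $\Fcox$.

\begin{construct}\label{con:fan}
For $\lambda\in C$, intersect the smallest face of $C$ containing $\lambda$ with all the cones $\Cone(J)$, $J\subset\Pi$, that contain $\lambda$. The resulting cones form the common refinement of $C$ and of the secondary fan of the vector configuration $\Pi$. Let $\Sigma$ be the fan of their $W$-translates, and let $\Fsig$ be its toroidal compactification.
\end{construct}

Exactly 22 simple roots have square $-2$. They are indexed by the set $\cA\subset\Z^4$ of exponents of those quartic monomials in $x_0,\dots,x_3$ that involve at most two variables, and we write them as $\alpha_m$, $m\in\cA$. Put $\bar m=m-(1,1,1,1)$, and let $\Delta$ be the convex hull of the $\bar m$. For $\lambda\in N_\R$ we define a polytope of dimension at most three,
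$$P_\lambda=\Big\{c\in\R_{\geq0}^{\cA}:\ \sum_m c_m\alpha_m=\lambda\Big\}.$$

\begin{mainthm}\label{thm:family}
The universal K3 surface extends over $\Fsig$. The family can be chosen with the following property. If a degeneration has monodromy invariant $\lambda\in C$ and $\dim P_\lambda=3$, then its limit in the family is a hypersurface in the union of the toric threefolds with polytopes
$$\Delta\cap\Cone(\bar m: c_m=0),\qquad c\text{ a vertex of }P_\lambda.$$
\end{mainthm}

The family is canonical. Along any one-parameter degeneration, its homogeneous coordinate ring is the intersection of the coordinate rings of all models that lie in the K-moduli stack of Ascher, DeVleming and Liu \cite{ADL23}. Our second result shows that it is necessary to subdivide $C$.

\begin{mainthm}\label{thm:coxeter}
The universal K3 surface does not extend over $\Fcox$.
\end{mainthm}

The obstruction comes from two of the nine Type II boundary components. The chamber $C$ contains twelve isotropic rays of type $E_8+E_8+\langle-4\rangle$ which satisfy a linear relation. For a flat family, this relation forces the fibers along a certain stratum to be quartic surfaces. That stratum lies in the closure of the $D_{17}$ boundary divisor, where no slc quartic occurs.

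A canonical choice of polarizing divisor $R\in|nL|$ defines a compactification $\Fbb^{\,R}$ by stable pairs $(X,\epsilon R)$. Alexeev and Engel \cite{AE23} proved that its normalization is semitoroidal when $R$ is \emph{recognizable}, and that the rational curve divisor is recognizable.

\begin{maincor}\label{cor:ksba}
For no canonical choice of polarizing divisor $R$ is the birational map $\Fcox\dashrightarrow\Fbb^{\,R}$ a morphism. In particular, the semifan of a recognizable divisor in degree 4 is never the Coxeter fan or a coarsening of it. Moreover, the universal K3 surface does not extend over $\Fbb$.
\end{maincor}

We do not construct a polarizing divisor on the family of Theorem \ref{thm:family}, and we do not claim that $\Fsig$ is the normalization of a stable pair compactification.

\subsection{Relation to Previous Work}

The model for this subject is Alexeev's theorem on abelian varieties and the second Voronoi fan \cite{Ale02}. For K3 surfaces, explicit answers are known in degree 2 \cite{AET23}, for elliptic surfaces \cite{ABE22} and for surfaces with a nonsymplectic involution \cite{AE22}. In all these cases the general surface has an involution, which a general quartic does not. It follows from \cite{AE23} that the universal surface extends over \emph{some} toroidal compactification in every degree, but the fan is not identified there. Gross, Hacking, Keel and Siebert have proposed a construction in every degree from the Mori fan of the mirror family. Hulek and Liese \cite{HL22} computed this fan in degree 2.

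In degree 4, Shah \cite{Sha81} described the GIT quotient, Laza and O'Grady \cite{LO18,LO19} predicted its relation to $\Fbb$, and Ascher, DeVleming and Liu \cite{ADL23} proved their predictions. The last work is our main input. It gives an Artin stack of slc surfaces, in which a degeneration usually has many limits.

Several of our methods have known sources. The description of the cusp in Section \ref{sec:cusp} adapts Looijenga's invariant theory for generalized root systems \cite{Loo80} to linearly dependent simple roots. For finite reflection groups the analogous result is due to Lorenz \cite{Lor01}. Section \ref{sec:family} uses the link between Chow quotients and secondary fans found by Kapranov, Sturmfels and Zelevinsky \cite{KSZ91}. The idea of using relations between isotropic rays in Section \ref{sec:coxeter} comes from abelian varieties, where the rank one forms in a second Voronoi cone are linearly independent \cite{ER94}.

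\section{Background Material}\label{sec:background}

We work over $\C$. We write $\TV(\tau)$ for the affine toric variety of a cone $\tau$. We use two standard facts about the analytic germ of a normal toric variety. Its class group is generated by the toric divisors, with relations given by monomials. Also, any normal finite cover of it that is \'etale in codimension one is toric with the same cone.

\subsection{The Reflection Group and the Cusp}

The reflections of $N$ are defined by the vectors of square $-2$ and by the vectors of square $-4$ with even divisibility. We call these \emph{nodal} and \emph{special} roots respectively. Let $M=N^*$. For a root $\alpha$ put $\alpha^*=-2\alpha/\alpha^2\in M$, so that $s_\alpha(\mu)=\mu+(\mu\cdot\alpha)\alpha^*$. The lattice $N$ is the even sublattice of the odd unimodular lattice of signature $(1,18)$, and the two have the same isometry group.

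\begin{theorem}[{\cite{VK78}; see also \cite[Chapter 28]{CS99}}]\label{thm:VK}
The chamber $C$ is a rational polyhedral cone with 37 walls, contained in the closed positive cone, and $O^+(N)=W\rtimes S_4$. There are 22 nodal simple roots. Their diagram is the edge graph of a tetrahedron with each edge divided into four segments, and $S_4$ acts on it in the natural way.
\end{theorem}

We identify this diagram with $\cA$. Thus $\alpha_m\cdot\alpha_{m'}$ is $1$ if $m,m'$ are consecutive points on an edge of the Newton simplex, and is $0$ for all other $m\neq m'$. A vector in the kernel of this Gram matrix is affine along each edge, and its values at the four vertices sum to zero. Hence the $\alpha_m$ span $N_\R$, and their linear relations are
\begin{equation}\label{eq:relations}
\sum_{m\in\cA}\langle\bar m,u\rangle\,\alpha_m=0,\qquad u\in\R^4.
\end{equation}
We put $\sigma=\Cone(\Pi)$ and $\sigma_\cA=\Cone(\alpha_m:m\in\cA)$. The cone $\sigma$ is dual to $C$ and contains $C$, and each simple root spans an extremal ray of $\sigma$. By \eqref{eq:relations}, $\dim P_\lambda=3$ if and only if $\lambda$ lies in the interior of $\sigma_\cA$.

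Let $N^+\subset N_\R$ be the positive cone and let $\Omega=(N_\R+iN^+)/N\subset N\otimes\C^*$. We write $q^\mu=\exp(2\pi i\,\mu\cdot z)$ for $\mu\in M$. The discriminant form of $N$ has automorphism group $\{\pm1\}$, so near the cusp $\FF$ is the quotient of an open subset of $\Omega$ by $O^+(N)$. Dividing only by $W$ gives a normal germ $U$ such that $U/S_4$ is the germ of $\Fbb$ at the cusp. Its local ring $\cO_U$ consists of the $W$-invariant Fourier series that converge near the cusp. The map $U\to U/S_4$ is \'etale in codimension one, since $W$ contains all reflections.

After a base change, the period map of a degeneration to the cusp lifts to an arc in $\Omega$ with $\ord(q^\mu)=\mu\cdot\lambda$ for some $\lambda\in C\cap N$. This $\lambda$ is the \emph{monodromy invariant}. It is well defined up to $S_4$ and scaling. The isotropic rays of $C$ correspond to the Type II boundary divisors of any toroidal compactification.

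\subsection{Quartic Surfaces and K-moduli}

Let $\mathfrak M$ be the GIT quotient of the space of quartic surfaces. ADE quartics are stable and slc quartics are semistable \cite{Sha81,LO18}. The quartics that are not ADE, or that have a nontrivial projective automorphism, form a subset of codimension at least two.

Let $\cH\subset\FF$ be the sum of the hyperelliptic and unigonal divisors. It is the Heegner divisor of the vectors of square $-4$ and even divisibility \cite{LO19}. Near the cusp its preimage in $\Omega$ is therefore the union of the loci $\{q^{\beta^*}=1\}$ over the special roots $\beta$. The map to $U$ is simply ramified along these loci. We also write $\cH$ for the closure of this divisor in any compactification.

\begin{theorem}[{\cite[Theorems 1.1--1.3 and Sections 4--5]{ADL23}}]\label{thm:ADL}
\leavevmode
\begin{enumerate}
\item The algebra $\bigoplus_k\cO(k\cH)$ on $\Fbb$ is finitely generated and defines a small modification $\Fhat\to\Fbb$. The period map identifies $\Fhat\setminus\cH$ with the open subset of $\mathfrak M$ of polystable slc quartics.
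\item For $0<\epsilon\ll1$, the variety $\Fhat$ is the good moduli space of the stack $\cM$ of K-semistable pairs $(Y,(1-\epsilon)X)$ that smooth to a quartic in $\PS^3$. Here $X\in|-K_Y|$ is slc. The threefold $Y$ is $\PS^3$ or one of three other Gorenstein canonical threefolds, and on each of these the general anticanonical divisor is an ADE K3 surface. Over a point $(X,L)\in\FF$ there is a single pair. It has finite automorphism group, and $-K_Y|_X=L^4$.
\item At every closed point of $\cM$ we have $-K_Y|_X=L^4$, where $(X,L)$ is a quartic, or a double cover of an irreducible quadric, or a Weierstrass surface over $\PS^1$ polarized by the section plus three fibers.
\end{enumerate}
\end{theorem}

We will twice need to extend a root of a polarization.

\begin{lemma}\label{lem:root}
Let $\pi\colon\cX\to S$ be flat and projective, and let $\cN$ be a line bundle on $\cX$. Suppose that $H^1(\cO_{\cX_s})=0$ and $\cN_s\simeq L^n$. Then $L$ extends to an $n$-th root of $\cN$ over an analytic neighbourhood of $s$.
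\end{lemma}

\begin{proof}
By the exponential sequence, the Picard group of the germ of $\cX$ along $\cX_s$ is the kernel of $H^2(\cX_s,\Z)\to(R^2\pi_*\cO_\cX)_s$. The target is torsion free, so the kernel contains $c_1(L)$.
\end{proof}

\subsection{Models of a Degeneration}\label{sec:models}

Let $X$ be a K3 surface over a discretely valued field of residue characteristic zero. By an \emph{slc model} we mean a flat projective model whose special fiber is slc with trivial dualizing sheaf. Equivalently, the model $\cX$ is normal, $(\cX,\cX_0)$ is log canonical and $K_\cX+\cX_0\sim0$ \cite[Chapter 2]{Kol23}. Any two slc models are crepant birational.

Each component of the special fiber of an slc model, over any finite extension, defines a valuation in the \emph{essential skeleton} of $X$. The skeleton is homeomorphic to the dual complex of a Kulikov model \cite{NX16}. In Type II it is a segment. Its endpoints correspond to rational surfaces, and its other rational points correspond to surfaces birationally ruled over an elliptic curve.

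\section{Explicit Description of the Cusp}\label{sec:cusp}

In this section we show that $U$ is toric, and we use this to compute the period map near the tetrahedron $x_0x_1x_2x_3=0$.

\subsection{Toric Coordinates}

\begin{lemma}\label{lem:theta}
For each $\alpha\in\Pi$ there is a holomorphic function $\theta_\alpha$ on $\Omega$ such that:
\begin{enumerate}
\item $\theta_\alpha-1$ is $q^{\alpha^*}$ times a power series in the $q^{\beta^*}$, $\beta\in\Pi$;
\item $s_\alpha\theta_\alpha=q^{-\alpha^*}\theta_\alpha$, and $s_\beta\theta_\alpha=\theta_\alpha$ for $\beta\in\Pi\setminus\{\alpha\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $(-\gamma\cdot\beta^*)_{\gamma,\beta\in\Pi}$ is a generalized Cartan matrix with Weyl group $W$. Take a realization with linearly independent simple roots $e_\beta$, and let $\varpi_\alpha$ be a fundamental weight \cite[Chapters 1 and 3]{Kac90}. Every $\varpi\in W\varpi_\alpha$ has the form $\varpi_\alpha-\sum n_\beta e_\beta$ with $n_\beta\in\Z_{\geq0}$, and $n_\alpha>0$ unless $\varpi=\varpi_\alpha$. Put $\mu(\varpi)=\sum n_\beta\beta^*$ and
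$$\theta_\alpha=\sum_{\varpi\in W\varpi_\alpha}q^{\mu(\varpi)}.$$
Then (1) is clear, and (2) follows from $\mu(s_\beta\varpi)=s_\beta\mu(\varpi)+\delta_{\alpha\beta}\beta^*$.

When $\operatorname{Im}z$ is in the interior of $C$, the series is dominated by $\prod_\beta(1-|q^{\beta^*}|)^{-1}$. The set of imaginary parts where it converges absolutely is convex, and it is $W$-invariant by (2). Hence this set contains $N^+$.
\end{proof}

For $\mu\in M$ we define
\begin{equation}\label{eq:Theta}
\Theta_\mu=q^\mu\prod_{\alpha\in\Pi}\theta_\alpha^{\,\mu\cdot\alpha}.
\end{equation}
By Lemma \ref{lem:theta} this function is $W$-invariant. It is multiplicative in $\mu$, and it is holomorphic for $\mu\in C$. We obtain a morphism $\Theta\colon U\to\TV(\sigma)=\Spec\C[M\cap C]$. Let $D_\alpha\subset\TV(\sigma)$ be the toric divisor of the ray through $\alpha$.

\begin{prop}\label{prop:toric}
The map $\Theta$ is an isomorphism onto the germ of $\TV(\sigma)$ at its fixed point. The pullback of $D_\alpha$ to $\Omega$ is the divisor of $\theta_\alpha$.
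\end{prop}

\begin{proof}
Fix $\lambda\in N$ in the interior of $C$. Filter both local rings by the valuation that gives the monomial $\mu$ the weight $\mu\cdot\lambda$. If $\mu\cdot\alpha<0$ for some $\alpha\in\Pi$, then $s_\alpha\mu$ has smaller weight than $\mu$. So the initial form of a $W$-invariant series is supported on $M\cap C$. The initial form of $\Theta_\mu$ is $q^\mu$, and therefore $\Theta$ induces an isomorphism of associated graded rings. Both valuations are divisorial and centered at the closed point, so by Izumi's theorem they define the usual adic topologies. Thus $\Theta$ is an isomorphism on completions, and hence on germs.

Let $Z$ be a prime divisor in $\Omega$. By \eqref{eq:Theta},
$$\sum_\alpha\ord_Z(\theta_\alpha)\,\alpha=\sum_\alpha\ord_Z(\Theta^*D_\alpha)\,\alpha.$$
At most one coefficient on the right is nonzero, because $Z$ maps onto a divisor. The simple roots span distinct extremal rays of a strictly convex cone, so the coefficients on the two sides agree.
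\end{proof}

We next compare these coordinates with the toroidal charts.

\begin{lemma}\label{lem:zariski}
Let $\lambda\in C$ with $\lambda^2>0$, and let $J\subset\Pi\cap\lambda^\perp$. If
$$\lambda+\sum_{\alpha\in J}k_\alpha\alpha=\sum_{\beta\in\Pi}c_\beta\beta\qquad\text{with all }c_\beta\geq0,$$
then $c_\alpha\geq k_\alpha$ for all $\alpha\in J$.
\end{lemma}

\begin{proof}
Put $\eta=\sum_{\alpha\in J}(c_\alpha-k_\alpha)\alpha=\lambda-\sum_{\beta\notin J}c_\beta\beta$. Distinct simple roots have nonnegative product, so $\eta\cdot\alpha\leq0$ for $\alpha\in J$. Write $\eta=\eta_+-\eta_-$, where $\eta_\pm$ are nonnegative combinations of disjoint subsets of $J$. Then $0\geq\eta\cdot\eta_-\geq-\eta_-^2$. Since $\lambda^\perp$ is negative definite, $\eta_-=0$.
\end{proof}

Let $\rho\subset C$ be a cone of $\Sigma$ whose relative interior contains a vector $\lambda$ with $\lambda^2>0$. Let $y$ be a point of the closed stratum of the toroidal chart $\TV(\rho)$. By Lemma \ref{lem:theta}(1), each $\theta_\alpha$ is holomorphic at $y$, and $\theta_\alpha(y)=1$ unless $\alpha\cdot\lambda=0$. We put
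$$J(y)=\{\alpha\in\Pi:\theta_\alpha(y)=0\}\subset\lambda^\perp,\qquad\lambda'=\lambda+\sum_{\alpha\in J(y)}\alpha.$$

\begin{lemma}\label{lem:chart}
Let $\tau$ be a cone spanned by simple roots that contains $\lambda'$ in its relative interior. Then the $\Theta_\mu$ define a morphism from a neighbourhood of $y$ to $\TV(\tau)$, which sends $y$ to the closed stratum.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:zariski}, $\tau$ contains $\lambda$ and $J(y)$. By Construction \ref{con:fan} it then contains $\rho$. So for $\mu\in\tau^\vee$ every factor of \eqref{eq:Theta} is holomorphic at $y$. The product vanishes at $y$ exactly when $\mu\cdot\lambda'>0$.
\end{proof}

\subsection{Quartics Near the Tetrahedron}

The stabilizer of $x_0x_1x_2x_3$ in $\operatorname{PGL}_4$ is $T\rtimes S_4$, where $T$ is the diagonal torus. A Luna slice at this point is the family
\begin{equation}\label{eq:slice}
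X_a=\Big\{x_0x_1x_2x_3+\sum_{m\in\cA}a_mx^m=0\Big\},\qquad a\in\C^\cA.
\end{equation}
Let $\widehat U\to U$ be the normalized pullback of $\Fhat\to\Fbb$.

\begin{prop}\label{prop:period}
The modification $\widehat U\to U$ is toric. Its cones are spanned by simple roots, and $\sigma_\cA$ is one of them. The fixed point $z_0\in\TV(\sigma_\cA)$ is the unique point of $\widehat U$ over the tetrahedron.

Furthermore, there are analytic coordinates $(b_m)_{m\in\cA}$ at the origin of the slice \eqref{eq:slice}, with $b_m$ of the same $T$-weight as $a_m$, in which the period map is given by
$$\Theta_\mu=\prod_{m\in\cA}b_m^{\,\mu\cdot\alpha_m}.$$
\end{prop}

\begin{proof}
Let $\psi=\prod(1-q^{\beta^*})$, where $\beta$ runs over the positive special roots. This converges on $\Omega$, because the number of roots of bounded height grows polynomially. A nodal simple reflection fixes $\psi$, and a special simple reflection $s_\alpha$ multiplies it by $-q^{-\alpha^*}$. Hence
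$$\Psi=\psi^2\prod_{\alpha\in\Pi\text{ special}}\theta_\alpha^{-2}$$
is a meromorphic function on $U$. Its divisor is $\cH-2D$, where $D$ is the sum of the $D_\alpha$ over the special simple roots.

It follows that $\widehat U=\Proj\bigoplus_k\cO_U(kD)$. This is the toric modification given by the normal fan of the polyhedron
$$\{\mu\in M_\R:\ \mu\cdot\alpha_m\geq0\text{ for }m\in\cA,\quad\mu\cdot\alpha\geq-1\text{ for special }\alpha\in\Pi\}.$$
Its cones are spanned by simple roots. The origin is a vertex with normal cone $\sigma_\cA$, and the corresponding point $z_0$ is fixed by $S_4$.

Near $z_0$ the function $\Psi$ is an equation for $\cH$. The vector $\sum_m\alpha_m$ lies in $C$ and in the interior of $\sigma_\cA$, so some $\lambda\in N$ is interior to both cones. The arc $q=t^\lambda$ tends to $z_0$, and $\Psi$ tends to $1$ along it. Thus $z_0\notin\cH$. By Theorem \ref{thm:ADL}(1), $z_0$ corresponds to a polystable quartic $f$.

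Let $G$ be the stabilizer of $f$ and let $V$ be a Luna slice, so that $V\git G\simeq\TV(\sigma_\cA)/S_4$ as germs. Outside a subset of codimension two, $G$ acts on $V$ freely and with closed orbits. Hence $V\git G^\circ$ is the maximal cover of this germ that is \'etale in codimension one, and its class group is the character group of $G^\circ$. This cover dominates $\TV(\sigma_\cA)$, so it is toric with cone $\sigma_\cA$. Its class group therefore has rank $22-19=3$. So $G^\circ$ is a maximal torus of $\operatorname{PGL}_4$, and $f$ is a semistable monomial. Thus $f=x_0x_1x_2x_3$.

Now $G/G^\circ$ has order 24, so the germs $\C^\cA\git T$ and $\TV(\sigma_\cA)$ are isomorphic, and so are their Cox rings. The $a_m$ are minimal homogeneous generators of the first, and the toric Cox coordinates $b_m$ are minimal homogeneous generators of the second. By \eqref{eq:relations}, both sets of degrees are copies of the configuration $(\bar m)_{m\in\cA}$, whose group of linear symmetries is $S_4$. After permuting the $x_i$, the functions $a_m$ and $b_m$ thus have the same weight. The displayed formula is the expression of a toric monomial in Cox coordinates.
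\end{proof}

\begin{cor}\label{cor:tetra}
A Type III degeneration with monodromy invariant $\lambda\in C$ tends to the tetrahedron in $\mathfrak M$ if and only if $\dim P_\lambda=3$.
\end{cor}

\begin{proof}
Let $y$ be its limit in a toroidal chart for $\Sigma$. By Lemma \ref{lem:chart}, the limit in $\widehat U$ is $z_0$ if and only if $\dim P_{\lambda'}=3$. In that case Lemma \ref{lem:zariski} shows that $J(y)$ consists of nodal roots and that $P_{\lambda'}$ is a translate of $P_\lambda$. Conversely, if $\lambda$ is interior to $\sigma_\cA$, then it has positive product with every special simple root. So $J(y)$ consists of nodal roots, and $\lambda'$ is interior to $\sigma_\cA$.
\end{proof}

\section{The Construction of the Family}\label{sec:family}

This section is devoted to the proof of Theorem \ref{thm:family}. The stack $\cM$ is locally a quotient by a torus, up to a finite group. We show that the modules of semi-invariants of this torus become invertible on $\Fsig$, and then we build the family from them.

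\subsection{Small Modifications}

\begin{prop}\label{prop:resolve}
Let $F$ be $\Fbb$ or $\Fhat$. Then $\Fsig\dashrightarrow F$ is a morphism.

Let $V\to F$ be a quasi-finite morphism from a normal variety that is \'etale in codimension one. Let $V^\Sigma$ be the normalization of the main component of $V\times_F\Fsig$. Suppose that $D$ is a Weil divisor on $V$ for which $\bigoplus_k\cO_V(kD)$ is finitely generated. Then, for sufficiently divisible $k$, the sheaf $\cO_V(kD)$ generates an invertible fractional ideal on $V^\Sigma$.
\end{prop}

\begin{proof}
The first assertion is clear for $\Fbb$. For $\Fhat$ it follows from the second assertion applied to $V=F=\Fbb$ and $D=\cH$. So we may assume the first assertion for $F$ and prove the second.

Let $V^+=\Proj\bigoplus_k\cO_V(kD)$. This is the small modification of $V$ on which $D$ becomes $\Q$-Cartier and relatively ample. We must show that $V^\Sigma\dashrightarrow V^+$ is a morphism. The question is analytically local on $V$, and it is unchanged by passing to normal finite covers. Over $\FF$ the variety $V$ has quotient singularities, so $V^+=V$ there.

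\emph{Points over the cusp.} We may assume that the germ $V$ covers a germ of $U$ or $\widehat U$. By Propositions \ref{prop:toric} and \ref{prop:period}, $V$ is then toric, and its cone is spanned by simple roots. The divisor $D$ is linearly equivalent to a toric divisor. Hence $V^+$ is given by a subdivision of this cone with no new rays. Lemma \ref{lem:chart} shows that the map to $V^+$ is a morphism.

\emph{Points of Type II.} Over a neighbourhood of a Type II point of $\Fbb$, the space $\Fsig$ has a smooth finite cover $Z$ whose boundary $E$ is a smooth family of abelian varieties over a disc \cite{AMRT75}. Pull back an ample class from $F$. Its null directions form a family of abelian subvarieties, whose cosets are the connected components of the fibers of $E\to F$.

Let $Z'$ be the normalized pullback of $Z$ to the germ $V$. By purity, $Z'\to Z$ is \'etale away from $E$. So $Z'$ is smooth and its reduced boundary $E'$ is \'etale over $E$. Thus the connected components of the fibers of $E'\to V$ are abelian varieties, and they move in smooth proper families that cover $E'$.

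Choose $k$ so that $kD$ is Cartier over $\FF$ and $\cO_V(kD)$ generates the $k$-th Veronese algebra. Write the fractional ideal it generates on $Z'$ as $\mathcal I\cdot\cO(D')$, where $\mathcal I$ is an ideal whose zero locus lies in $E'$ and has codimension at least two in $Z'$. For each component of $E'$, some section of $\cO(D')$ does not vanish on that component. Hence $D'$ is effective on the general member of each of our families of abelian varieties, and on every member by semicontinuity. Effective divisors on abelian varieties are nef, so $D'$ is nef over $V$.

Let $Z''$ be the normalized blowup of $\mathcal I$, and write $\mathcal I\cO_{Z''}=\cO(-B)$. There is a morphism $Z''\to V^+$, and $D'-B$ is pulled back from $V^+$. So $B$ is effective and nef over $V^+$. It is also exceptional, because the boundary has codimension at least two in $V^+$. The negativity lemma gives $B=0$, as required.
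\end{proof}

\subsection{Local Charts of the K-moduli Stack}

We replace $\cM$ by its normalization, which has the same good moduli space. By \cite{AHR20}, \'etale locally on $\Fhat$ it has the form $[\Spec A/G]$. Here $A$ is a normal domain, and $G$ is the reductive stabilizer of a closed point $(Y,X)$, which corresponds to a fixed point of $\Spec A$.

\begin{lemma}\label{lem:local}
The identity component $T$ of $G$ is a torus. After shrinking the chart, there is a finite normal subgroup $K\subset G$ such that, outside a subset of codimension two, $G/K$ acts on $\Spec A^K$ freely and with closed orbits.
\end{lemma}

\begin{proof}
The pair $(Y,X)$ is log canonical with $K_Y+X\sim0$. So $Y\setminus X$ has a logarithmic volume form and is not covered by affine lines. Hence $G$ contains no additive subgroup, and $T$ is a torus.

The pairs with a given threefold $Y$ form an irreducible locus in $\cM$. If $Y\neq\PS^3$, this locus has positive codimension and its general surface is ADE. If $Y=\PS^3$, the surfaces that are not ADE have codimension at least two. So the complement of the preimage of $\FF$ has codimension at least two in $\Spec A$. Over $\FF$ all orbits are closed.

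Let $K$ be the kernel of the action of $G$ on $|L|$. By Theorem \ref{thm:ADL}(3), $K$ acts on $X$ through a finite group. Indeed, in the first two cases $|L|$ defines a finite map. In the third case $K$ preserves the section and every fiber, and the general fiber is not cuspidal because $X$ is slc. If a copy of $\C^*$ in $G$ fixed $X$ pointwise, then $Y$ would be the projective cone over $X$. This cone is not canonical, as $K_X\sim0$. Therefore $K$ is finite.

By Lemma \ref{lem:root}, the vector bundle with fibers $\operatorname{End}H^0(L)$ extends from the preimage of $\FF$ to a neighbourhood of the fixed point. The extension is unique, so it is $G$-equivariant. Since $G$ is reductive, it is equivariantly trivial after shrinking. In codimension one, nontrivial stabilizers occur only along $\cH$, and there they act on the surface through the hyperelliptic or unigonal involution. These involutions act trivially on $|L|$. By the equivariant triviality, all stabilizers in codimension one lie in $K$.
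\end{proof}

\subsection{The Family}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Cover $\cM$ by finitely many charts as in Lemma \ref{lem:local}. For such a chart, $V=\Spec A^{TK}\to\Fhat$ is \'etale in codimension one. For each character $\chi$ of $TK/K$, the algebra of semi-invariants $\bigoplus_kA^K_{k\chi}$ is finitely generated, and by Lemma \ref{lem:local} it has the form $\bigoplus_k\cO_V(kD)$. So Proposition \ref{prop:resolve} applies to it.

\emph{Step 1: the local family.} Let $S$ be the normalization of $\Fsig$ in a large finite Galois extension of its function field. Then, \'etale locally, $S$ maps to $V^\Sigma$ for one of the charts, and the generic point lifts to a homomorphism $\eta\colon A\to\C(S)$.

Let $\chi$ be a character of $T$. For sufficiently divisible $k$, the set $\eta(A^K_{k\chi})$ generates an invertible fractional ideal $\cO_S(-kB_\chi)$. Choose finitely many homogeneous generators of $A^K$. The coefficient of a prime divisor in $B_\chi$ is the least order of a monomial of weight $\chi$ in these generators, with nonnegative rational exponents. So the $\Q$-Cartier divisor $B_\chi$ is subadditive in $\chi$, and it is linear on each cone of the secondary fan of the weights of the generators.

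After enlarging $S$ by finitely many roots of functions, all the $B_\chi$ are Cartier. Then
$$\mathcal B=\bigoplus_\chi\cO_S(-B_\chi)\,e^\chi$$
is a finitely generated $\cO_S$-algebra. As $A$ is integral over $A^K$, the rule $a\mapsto\eta(a)e^\chi$ for $a\in A_\chi$ defines a homomorphism $A\to\mathcal B$.

Let $R=\bigoplus_kR_k$ be the homogeneous coordinate ring of the family of surfaces over $\Spec A$, polarized by $-K_Y|_X$. We define
$$\mathcal R=(R\otimes_A\mathcal B)^T,\qquad\cX=\Proj_S\mathcal R.$$
The algebra $\mathcal R$ is finitely generated. Each $R_k$ is an equivariant direct summand of a free $A$-module with a homogeneous basis. So $\mathcal R_k$ is a direct summand of a sum of line bundles $\cO_S(-B_\chi)$. Thus $\cX\to S$ is flat and projective. Over $\FF$ the scheme $\Spec\mathcal B$ is a $T$-torsor, and $\cX$ is the family of K3 surfaces.

\emph{Step 2: the fibers.} Let $s\in S$, and let $\cO\subset\C(S)$ be a discrete valuation ring dominating $\cO_{S,s}$, with uniformizer $t$. The order of $B_\chi$ in $\cO$ is a convex, integer valued, piecewise linear function of $\chi$. So it equals $\max_u\langle u,\chi\rangle$ for a finite set of cocharacters $u$. Hence
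$$\mathcal B\otimes\cO=\bigcap_u\mathcal B_u,\qquad\text{where }\ \mathcal B_u=\bigoplus_\chi t^{\langle u,\chi\rangle}\cO\,e^\chi.$$
Each $\Spec\mathcal B_u$ is a $T$-torsor with an equivariant map to $\Spec A$. It therefore defines a map $\Spec\cO\to\cM$, and so an slc model $\cX_u=\Proj R_u$. Using the direct summands of Step 1, we obtain
\begin{equation}\label{eq:intersection}
\mathcal R\otimes\cO=\bigcap_uR_u.
\end{equation}

The rings $R_u$ are normal and the rings $R_u/t$ are reduced. So $\mathcal R\otimes\cO$ is normal, and its reduction modulo $t$ embeds in $\prod_uR_u/t$. Hence the special fiber of $\cX_\cO$ is reduced, and each minimal prime over $t$ is the contraction of a minimal prime over $t$ in some $R_u$. The local rings at these two primes are discrete valuation rings of the same field, so they are equal. Thus every component of the special fiber is, as a valuation, a component of an slc model.

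Let $\omega$ be a 2-form that generates the relative dualizing sheaf of one, and hence of every, $\cX_u$. By the last paragraph it has no zeros or poles on $\cX_\cO$. So $\cX_\cO$ is crepant birational to the $\cX_u$, and it is an slc model. Its special fiber is a base change of $\cX_s$. Therefore $\cX_s$ is slc with trivial dualizing sheaf.

\emph{Step 3: gluing.} Consider any extension of the generic pair to a map $\Spec\cO'\to\cM$, where $\cO'$ is a finite extension of $\cO$. After an unramified extension it lifts to $[\Spec A/T]$. It is then given by $\mathcal B_u$ for a rational cocharacter $u$ with $\langle u,\chi\rangle\leq\ord B_\chi$ for all $\chi$. So \eqref{eq:intersection} is the intersection over \emph{all} such extensions, and it does not depend on the chart. Applying this at the codimension one points of $S$, we see that the locally free sheaves $\mathcal R_k$ glue. This proves that the universal K3 surface extends over $\Fsig$.

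\emph{Step 4: the limits when $\dim P_\lambda=3$.} By Corollary \ref{cor:tetra}, we can use the slice \eqref{eq:slice} as our chart. Let $s$ be a limit point of the degeneration in $S$, and choose $\cO$ as in Step 2. The monodromy invariant $\lambda_1$ of $\cO$ lies in the relative interior of the same cone of $\Sigma$ as $\lambda$. So $P_{\lambda_1}$ and $P_\lambda$ have the same normal fan.

The models in $\cM$ are the $T$-translates of $(b_m)$ with coordinates of nonnegative order. By Proposition \ref{prop:period} and \eqref{eq:relations}, their order vectors are the rational points of $P_{\lambda_2}$, where $\lambda_2=\lambda_1+\sum\ord(\theta_\alpha)\alpha$. By Lemma \ref{lem:zariski}, $P_{\lambda_2}$ is a translate of $P_{\lambda_1}$.

Now apply Step 1 to the anticanonical ring of $\PS^3$, which surjects onto $R$. By \eqref{eq:intersection}, the result is Mumford's toric degeneration of $\PS^3$ for the support function of $P_{\lambda_2}$ on $\Delta$. The domains of linearity of this function are the intersections of $\Delta$ with the normal cones $\Cone(\bar m:c_m=0)$ at the vertices $c$. The family $\cX_\cO$ is a flat hypersurface in this degeneration, which completes the proof.
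\end{proof}

\section{The Obstruction for the Coxeter Fan}\label{sec:coxeter}

In this section we prove Theorem \ref{thm:coxeter} and Corollary \ref{cor:ksba}. We first study the two Type II boundary components that are involved.

\subsection{The $E_8+E_8+\langle-4\rangle$ and $D_{17}$ Rays}

Let $\mathcal U\subset\Z^4$ be the set of the 24 permutations of $(0,1,2,3)$, and let $\sgn(u)$ be the sign of the permutation. For $u\in\mathcal U$, write $u'=(3,3,3,3)-u$. Then $u'\in\mathcal U$ and $\sgn(u')=\sgn(u)$. We put
$$c^u_m=\max(0,\langle\bar m,u\rangle),\qquad\delta_u=\sum_{m\in\cA}c^u_m\alpha_m.$$
By \eqref{eq:relations} we have $\delta_u=\delta_{u'}$. Each $m\in\cA$ is fixed by a transposition of the variables, and therefore
\begin{equation}\label{eq:sign}
\sum_{u\in\mathcal U}\sgn(u)\,c^u=0.
\end{equation}
Let $\tau$ be the face of $C$ orthogonal to the four roots that correspond to the monomials $x_i^4$.

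\begin{lemma}\label{lem:face}
Each $\delta_u$ is a nonzero isotropic vector in $C$, and $\sum_u\delta_u$ lies in the relative interior of $\tau$. The face $\tau$ is not contained in $\sigma_\cA$.
\end{lemma}

\begin{proof}
Take $u=(0,1,2,3)$. The function $\langle\bar m,u\rangle$ has values $-6,-2,2,6$ at the four vertices of the diagram. On each edge where it changes sign, it vanishes at a node. These nodes are $x_0^2x_3^2$, $x_1^2x_2^2$, $x_0x_2^3$ and $x_1^3x_3$. So the supports of $c^u$ and $c^{u'}$ are disjoint and orthogonal. They are two copies of $\widetilde E_8$.

Using the two expressions $\delta_u=\delta_{u'}$, we find that $\delta_u\in C$ and $\delta_u^2=0$. We also find that $\delta_u\cdot\alpha_m$ is positive at the four nodes above and zero at all other nodes. Hence $\sum_u\delta_u$ is orthogonal to the four vertex roots and to no other $\alpha_m$. It is a strictly positive combination of the $\alpha_m$, so it is not orthogonal to any special simple root. This proves the first statement.

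We have $N\simeq H\oplus D_{17}$. Let $\delta$ be a primitive isotropic vector of $H$, which we may assume lies in $C$. The roots orthogonal to $\delta$ are $\pm e_i\pm e_j+k\delta$ and $\pm2e_i+2k\delta$. They define the affine reflection group $\widetilde B_{17}$. So the nodal simple roots orthogonal to $\delta$ form a diagram $D_{17}$, which contains an induced path with 16 nodes.

If one vertex $x_i^4$ is removed from $\cA$, what remains is a cycle of 12 nodes with three equally spaced tails of 3 nodes. Its longest induced path has $3+9+3=15$ nodes. So our $D_{17}$ contains all four vertices, which means that $\delta\in\tau$.

Suppose that $\delta=\sum c_m\alpha_m$ with $c_m\geq0$. From $0=\delta^2=\sum c_m\,\alpha_m\cdot\delta$ we see that $c$ is supported on $D_{17}$. This is impossible, as $D_{17}$ is negative definite.
\end{proof}

Let $\mathsf B_k$ be the set of $p\in\Z^4_{\geq0}$ with $|p|=k$ and at least one zero entry. The monomials $x^p$, $p\in\mathsf B_k$, form a basis of $H^0(X_a,\cO(k))$ for $a=0$. Hence they form a basis for all $a$ in a $T$-invariant Zariski neighbourhood of $0$.

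\begin{lemma}\label{lem:E8}
Let $\nu$ be a discrete valuation on a field containing $\C\{b\}$, which restricts to the monomial valuation with $\nu(b_m)=c^u_m$. Let $(\cX,\cN)$ be a polarized slc model of $(X_a,\cO(n))$ over the valuation ring of $\nu$. Then there is a concave piecewise linear function $\chi$ on $[0,3]$ such that, for all $k$ divisible by $n$,
$$H^0(\cX,\cN^{k/n})=\Big\{\sum_{p\in\mathsf B_k}\gamma_px^p:\ \nu(\gamma_p)+k\,\chi\big(\langle p,u\rangle/k\big)\geq0\text{ for all }p\Big\}.$$
\end{lemma}

\begin{proof}
We may pass to finite extensions of the field. By Proposition \ref{prop:period} the monodromy invariant is $\delta_u$, so the degeneration has Type II.

Any monomial in the $b$'s with the same $T$-weight as $b_m$ has order at least $c^u_m$. The same holds with $a$ in place of $b$. So $\nu$ is also the monomial valuation with $\nu(a_m)=c^u_m$.

Choose $t$ with $\nu(t)=1$. For rational $s\in[0,1]$, use the coordinates $t^{su_i}x_i$ on $\PS^3$. This replaces $a_m$ by $t^{-s\langle\bar m,u\rangle}a_m$, which is still integral. Up to the action of $T$, the special fiber $X^s$ is the generic quartic \eqref{eq:slice} supported on the following set of $m$:
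$$\langle\bar m,u\rangle\leq0\ \text{ if }s=0,\qquad\langle\bar m,u\rangle=0\ \text{ if }0<s<1,\qquad\langle\bar m,u\rangle\geq0\ \text{ if }s=1.$$
Each $X^s$ is slc, being a deformation of the tetrahedron. It is integral, because its Newton polytope has dimension at least two and no variable divides its equation. So $X^s$ defines a point $\nu_s$ of the essential skeleton. On forms of degree $k$ it is given by
$$\nu_s\Big(\sum_{p\in\mathsf B_k}\gamma_px^p\Big)=\min_p\big(\nu(\gamma_p)-s\langle p,u\rangle\big).$$
For real $s$, this formula gives a continuous injection of $[0,1]$ into the skeleton.

The Newton polytopes of $X^0$ and $X^1$ have dimension three, so these surfaces have resolutions with $h^{1,0}=0$ \cite{DK86}. They are therefore not ruled over an elliptic curve. By Section \ref{sec:models}, $\nu_0$ and $\nu_1$ are the endpoints of the skeleton, and so the $\nu_s$ fill the whole skeleton.

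The components of the special fiber of $\cX$ thus correspond to valuations $\nu_{s_1},\dots,\nu_{s_r}$. The order of a section of $\cN^{k/n}$ along the $j$-th component is $\nu_{s_j}+ke_j$ for a constant $e_j$. Since $\cX$ is normal, the lemma holds with $\chi(\ell)=\min_j(e_j-s_j\ell)$.
\end{proof}

\begin{lemma}\label{lem:kinks}
Let $\chi_u$, $u\in\mathcal U$, be concave piecewise linear functions on $[0,3]$. Suppose that
$$\sum_{u\in\mathcal U}\sgn(u)\,\chi_u(\langle p,u\rangle)=0$$
for all $p$ in the boundary of the simplex $\{p\in\R^4_{\geq0}:|p|=1\}$. Then every $\chi_u$ is affine.
\end{lemma}

\begin{proof}
Fix $u$, and take the facet of the simplex at whose three vertices $u$ has the values $0,1,3$. If $v\in\mathcal U$ has the same level lines as $u$ on this facet, then its three values are an affine image of $(0,1,3)$. They must be $(0,1,3)$ or $(3,2,0)$, so $v=u$ or $v=u'$.

A break point of $\chi_u$ in $(0,3)$ gives a line across the facet along which the term of $u$ bends. At a general point of this line, the only other term that can bend is that of $u'$. Both terms are concave and have the same sign, so they cannot cancel.
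\end{proof}

\subsection{The Proofs of Theorem \ref{thm:coxeter} and Corollary \ref{cor:ksba}}

\begin{proof}[Proof of Theorem \ref{thm:coxeter}]
Suppose that $(\cX,\cN)\to S$ is a family over a finite cover of $\Fcox$, as in Definition \ref{def:extends}.

\emph{Step 1: comparison with the quartics.} The $\theta_\alpha$ equal $1$ at the fixed point of the toroidal chart $\TV(C)$. So $q^\mu\mapsto\Theta_\mu$ is an automorphism of the germ at this point, which preserves the strata and the monomial valuations. We use the $\Theta_\mu$ as toric coordinates on this germ.

Let $Z$ be the spectrum of the analytic local ring of $\TV(\widetilde C)$ at its fixed point, where
$$\widetilde C=\Big\{c\in\R^\cA_{\geq0}:\ \sum c_m\alpha_m\in C\Big\}.$$
It has toric maps to $\C^\cA$, with coordinates $b_m$, and to $\TV(C)$. Choose a normal finite Galois cover $Z'\to Z$ that maps to $S$. Over $Z'$ we have both the family $\cX$ and the family of quartics $X_a$.

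Let $Z'_0\subset Z'$ be the preimage of the open torus. By Proposition \ref{prop:period}, the two families have the same moduli map $Z'_0\to\FF$. They are isomorphic over $Z'_0$, because their polarized isomorphism scheme is finite and generically of degree one over a normal base. Under this isomorphism $\cN$ and $\cO(n)$ differ by a line bundle on $Z'_0$. This bundle is torsion, since the direct images of high powers of both polarizations are free over the local scheme $Z'$.

After replacing $\cN$ by a power, we can therefore fix an isomorphism $\cN\simeq\cO(n)$ over $Z'_0$. We can also assume that $\mathcal V_k=\pi_*\cN^{k/n}$ is free and commutes with base change for all positive $k$ divisible by $n$. Fix a basis of $\mathcal V_k$. The monomials $x^p$, $p\in\mathsf B_k$, give a square matrix $g_k$ with columns $g_p$, which is invertible on $Z'_0$.

\emph{Step 2: three inequalities and equalities.} For $c\in\widetilde C\cap\Z^\cA$, let $v_c$ be the monomial valuation on $Z$. For an extension $\nu$ of $v_c$ to $Z'$, let $\phi_\nu(p)$ be the least order of $x^p$ along a component of the special fiber of $\cX$ over the valuation ring of $\nu$. This is a minimum of linear functions of $p$. As the special fiber is reduced, $\phi_\nu(p)$ is also the least order of an entry of $g_p$ when $p\in\mathsf B_k$. Let $\phi_c$ be the average of $\phi_\nu$ over the extensions $\nu$.

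First, $\phi_c(p)$ is concave and homogeneous in $c$. Indeed, take the norm from $Z'$ to $Z$ of a linear combination of the entries of $g_p$ with indeterminate coefficients. By Gauss's lemma, $\deg(Z'/Z)\,\phi_c(p)$ is the least value of $v_c$ on a coefficient of this norm. These coefficients have poles only on the toric boundary, so their orders are minima of linear functions of $c$.

Second, the average $\ell_k(c)$ of $\nu(\det g_k)$ is linear in $c$. Indeed, the divisor of the norm of $\det g_k$ is supported on the toric boundary, so this norm is a monomial times a unit.

Third, for every $\nu$ we have
\begin{equation}\label{eq:hadamard}
\sum_{p\in\mathsf B_k}\phi_\nu(p)\leq\nu(\det g_k).
\end{equation}
Equality holds if and only if suitable multiples of the $x^p$ form a basis of $\mathcal V_k$ over the valuation ring of $\nu$.

\emph{Step 3: the linear relation.} By Lemma \ref{lem:face}, each $c^u$ lies in $\widetilde C$. By Lemma \ref{lem:E8}, equality holds in \eqref{eq:hadamard} for every extension of $v_{c^u}$, and $\phi_{c^u}(p)=k\,\chi_u(\langle p,u\rangle/k)$ for a concave piecewise linear function $\chi_u$.

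Let $c=\sum r_uc^u$ with $r_u\in\Z_{\geq0}$. Step 2 gives
$$\ell_k(c)\ \geq\ \sum_{p\in\mathsf B_k}\phi_c(p)\ \geq\ \sum_ur_u\sum_{p\in\mathsf B_k}\phi_{c^u}(p)\ =\ \sum_ur_u\,\ell_k(c^u)\ =\ \ell_k(c).$$
So equality holds in \eqref{eq:hadamard} for every extension of $v_c$, and
\begin{equation}\label{eq:linear}
\phi_c(p)=\sum_ur_u\,\phi_{c^u}(p)\qquad\text{for all }p\in\mathsf B_k.
\end{equation}
By \eqref{eq:sign}, the sum of the $c^u$ over even $u$ equals the sum over odd $u$. Apply \eqref{eq:linear} to both sums and to all $k$. We find that the $\chi_u$ satisfy the hypothesis of Lemma \ref{lem:kinks}. Hence they are affine, and each $\phi_{c^u}$ is linear.

\emph{Step 4: a quartic fiber.} Take $c=\sum_uc^u$, and let $\nu$ be an extension of $v_c$. By \eqref{eq:linear}, $\phi_c$ is linear on each facet of $\R^4_{\geq0}$. It is an average of concave functions, so $\phi_\nu$ is also linear on each facet. After a finite extension, we can rescale the $x_i$ so that $\phi_\nu$ vanishes on the four coordinate axes. Then $\phi_\nu$ vanishes on the boundary of the orthant, and it is nonnegative inside by concavity.

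Thus all monomials of degree $k$ lie in $\mathcal V_k$ over the valuation ring of $\nu$. They span it, by the equality in \eqref{eq:hadamard}. It follows that, over this valuation ring, $\cX$ is the closure of its generic fiber in $\PS^3$. Its special fiber is therefore an slc quartic. This quartic is semistable, and its class in $\mathfrak M$ is the tetrahedron because $\nu(b_m)>0$ for all $m$.

\emph{Step 5: the contradiction.} Let $s$ be a general closed point of the center of $\nu$ on $S$. By Lemma \ref{lem:face}, it lies over the stratum of $\Fcox$ that corresponds to $\tau$. By Step 4 and Lemma \ref{lem:root}, all fibers near $s$ are quartics. So $S\dashrightarrow\mathfrak M$ is a morphism near $s$, and it sends $s$ to the tetrahedron.

Let $\lambda\in N$ lie in the relative interior of $\tau$. Since $S\to\Fcox$ is finite and open, a multiple of $\lambda$ is the monodromy invariant of an arc through $s$. By Corollary \ref{cor:tetra}, $\lambda\in\sigma_\cA$. Hence $\tau\subset\sigma_\cA$, which contradicts Lemma \ref{lem:face}.
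\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ksba}]
The space $\Fbb^{\,R}$ is the coarse space of a proper Deligne--Mumford stack of stable pairs $(X,\epsilon R)$, where $X$ is slc with trivial dualizing sheaf and $R$ is an ample $\Q$-Cartier divisor \cite{AET23,AE23}. Such a stack has a finite cover by a scheme. So a morphism $\Fcox\to\Fbb^{\,R}$ would give a family of stable pairs over a normal finite cover of $\Fcox$.

On an ADE K3 surface, $(X,\epsilon R)$ is stable for every $R\in|nL|$. By uniqueness of stable limits, the fibers over $\FF$ are therefore the K3 surfaces themselves. Polarizing the family by a multiple of $R$ contradicts Theorem \ref{thm:coxeter}.

Finally, $\Fcox$ maps to the semitoroidal compactification of any coarsening of the Coxeter fan \cite{Loo03}, and in particular to $\Fbb$. This gives the remaining statements.
\end{proof}

\end{document}
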